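\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\oQp}{\overline{\mathbb Q}_p}
\newcommand{\oK}{\overline{K}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\tF}{\widetilde{\mathcal F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Att}{\mathrm{Att}}
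\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Bc}{B_{\mathrm{cris}}}

\begin{document}

\title{Quintic Threefolds with Good Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth quintic threefolds over $\QQ$ with good reduction
outside a given finite set of primes are not Zariski dense in their moduli
space. The same holds over every number field which has a real place and does
not contain $\sqrt5$. No semisimplicity of Galois representations is assumed.
The proof uses the $p$-adic period map of the cyclic covers of $\PP^4$
branched along the quintics, at a prime which is inert in $\QQ(\zeta_5)$. Its
main step is the codimension estimate in Theorem \ref{thmcodim}.
\end{abstract}

\maketitle

\section*{Introduction}
Faltings \cite{F1} proved that a number field carries only finitely many curves
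of given genus $g\geq2$ with good reduction outside a given finite set $S$ of
places. Javanpeykar and Loughran \cite{JL1} conjectured the same for smooth
hypersurfaces of given dimension and degree, and showed that this would follow
from the Lang--Vojta conjecture. The known cases ultimately rest on abelian
varieties: hypersurfaces of Hodge level at most one \cite{JL1}, quartic
surfaces and cubic fourfolds \cite{A2}, and sextic surfaces \cite{JL2}. Among
threefolds in $\PP^4$ this covers the degrees up to four. The next case is the
quintic, the basic example of a Calabi--Yau threefold.

Lawrence and Venkatesh \cite{LV} found a method which does not need abelian
varieties. On a residue disc the crystalline cohomology and its Frobenius
operator are constant, while the Hodge filtration moves. Integral points yield
only finitely many Galois representations up to semisimplification, and this
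confines their Hodge filtrations to a subvariety of a flag variety. If the
codimension of that subvariety is at least the dimension of the base, a theorem
of Bakker and Tsimerman \cite{BT} shows that the integral points are not
Zariski dense. In \cite{LV} this gives non-density, over $\QQ$, for
hypersurfaces whose dimension is large and whose degree is large in terms of
the dimension. Lawrence and Sawin \cite{LS} developed the method further and
proved finiteness for hypersurfaces in abelian varieties. The quintic
threefold is far outside the range of \cite{LV}: its period domain has
dimension $5354$, whereas the stabilizer of the Hodge decomposition, which is
used there to bound the centralizer of Frobenius, has dimension $10202$. The
best earlier result for quintics that we know of is the general theorem of
Ellenberg, Lawrence and Venkatesh \cite{ELV}, by which the number of integral
moduli points of height at most $B$ is $O(B^\epsilon)$.

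In this paper we prove non-density for quintic threefolds; see Theorem
\ref{thmmain} and Corollary \ref{cormoduli}. Over $\QQ$ the result reads as
follows.
\begin{quote}
\emph{For every finite set of primes $S$ there is a non-zero invariant of
quintic forms in five variables which vanishes on all smooth quintic
threefolds over $\QQ$ with good reduction outside $S$.}
\end{quote}
We do not prove the full finiteness conjecture. We obtain finiteness only for
the Hodge generic members (Corollary \ref{corgeneric}).

Instead of the threefold $F=0$ we use the fourfold $y^5=F$, following an idea
of Carlson and Toledo \cite{CT}. Its primitive cohomology is the sum of four
eigenspaces of dimension $205$. At a prime $p\equiv2\bmod5$ Frobenius permutes
these cyclically, so that its centralizer is the automorphism group of one
bilinear form in $205$ variables. The use of an inert prime to shrink the
centralizer is taken from \cite{LV,LS}. Here it does not suffice, since the
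centralizer can still be larger than the flag variety $\cF$:
$$
\dim \mathrm O(205)=20910\,,\qquad \dim\cF=18050\,.
$$
However, the Hodge filtration is determined by four subspaces whose dimensions
$65,35,15,5$ add up to only $120$. A large part of the centralizer therefore
fixes it, and the Gram matrix of the four subspaces has $710$ moduli. We show
that fixing the semisimplification imposes at least half as many conditions,
up to an error which measures the failure of Hodge symmetry on the
Jordan--H\"older factors. Hodge symmetry for these factors is not known in
general, and the error could be fatal. We deal with it by an alternative.
Either some inert prime has a Frobenius eigenvalue which is not an eighth root
of unity, and then there are enough additional moduli to absorb the error. Or
the semisimplification is potentially abelian, and then the error is zero.

Section \ref{section 1} collects the facts about the family of fourfolds; they
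are known or follow by known arguments. The new part is the linear algebra in
Section \ref{section 2} and the alternative just described, which is carried
out in Section \ref{section 3}.

\section{The cohomology of cyclic quintic fourfolds}\label{section 1}
Throughout the paper $K$ is a number field with a fixed embedding
$K\subset\RR$ and with $\sqrt5\notin K$. Thus $L=K(\zeta_5)$ has degree $4$
over $K$. We let $S$ be a finite set of finite places of $K$, including those
above $5$, and $\cO$ the ring of $S$-integers.

Let $U\subset\mathbb A^{126}$ be the scheme over $\ZZ[\frac15]$ of quintic
forms in $x_0,\ldots,x_4$ with invertible discriminant. For $F\in U$ the
fourfold
$$
Y_F\,:\quad y^5=F(x_0,\ldots,x_4)
$$
in $\PP^5$ is smooth. The group scheme $\mu_5$ acts on it through $y$, with
quotient $\PP^4$. In every cohomology theory we consider
$H^4_{\mathrm{prim}}(Y_F)(2)$. It has weight $0$, has no $\mu_5$-invariants,
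and carries a perfect symmetric pairing $\langle\:,\:\rangle$. We write $D_F$,
or just $D$, for the de Rham realization. Then
$$
D=D_1\oplus D_2\oplus D_3\oplus D_4\,,
$$
where $\zeta\in\mu_5$ acts on $D_a$ by $\zeta^a$. The indices are read modulo
$5$, and the pairing makes $D_{-a}$ the dual of $D_a$.

Let $R$ be the Jacobian ring of $F$. Its Hilbert series is $(1+t+t^2+t^3)^5$.
In characteristic $0$ Griffiths' residues \cite{G} give
$\gr^i_\Fil D_a\simeq y^{a-1}R_{10-5i-a}$, so the Hodge numbers are
\begin{equation}\label{eq:hodge}
\begin{array}{r|cccc}
&D_1&D_2&D_3&D_4\\ \hline
i=1&65&35&15&5\\
i=0&135&155&155&135\\
i=-1&5&15&35&65
\end{array}
\end{equation}
On the graded pieces the Gauss--Manin connection acts, up to non-zero
constants, through multiplication by $R_5$. By Macaulay's duality theorem,
\begin{equation}\label{eq:macaulay}
R_5\times R_j\rightarrow R_{j+5}\quad\textrm{has zero left and right kernel for }
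0\leq j\leq10.
\end{equation}

Since $\Fil^0D=(\Fil^1D)^\perp$, the Hodge filtration is determined by
$\Fil^1D$. Let $\cF(D)$ be the variety of all systems of subspaces
$N_a\subset D_a$ of dimensions $65,35,15,5$ with
$\langle N_1,N_4\rangle=\langle N_2,N_3\rangle=0$. It is the product of a flag
variety of $D_1$ and a flag variety of $D_2$, and
\begin{equation}\label{eq:dimF}
\dim\cF(D)=9775+8275=18050.
\end{equation}

\begin{proposition}\label{propCT}
\textup{(\cite{CT} \S7)}
Let $\Delta$ be a set of vectors of equal non-zero norm which spans a
non-degenerate hermitian space of signature $(r,s)$, with $r+s>1$. Let
$\xi\neq\pm1$ be a root of unity and let $\Lambda$ be the group generated by
the complex reflections with eigenvalue $\xi$ in the vectors of $\Delta$. If
$\Delta$ is a single $\Lambda$-orbit, then $\Lambda$ is finite or has Zariski
dense image in $\mathrm{PU}(r,s)$.
\qed
\end{proposition}

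\begin{lemma}\label{lemmono}
Over $U(\CC)$, the identity component of the Zariski closure of the monodromy
group is $\SL(D_1)\times\SL(D_2)$.
\end{lemma}
\begin{proof}
We follow \cite{CT}. The discriminant is irreducible, so $\pi_1(U(\CC))$ is
generated by the conjugates of one meridian. Along a meridian $Y_F$ acquires
one singular point, with local equation $y^5=z_1^2+\ldots+z_4^2+t$. The
vanishing cycles span a non-degenerate subspace which meets each $D_a$ in a
line. The monodromy is trivial on its orthogonal complement, and on the
subspace itself it is induced by $(y,z)\mapsto(e^{2\pi i/5}y,-z)$. So a
meridian acts on $D_a$ as a complex reflection with eigenvalue $\xi^a$, where
$\xi$ is a primitive fifth root of unity.

By the theorem of the fixed part \cite{D1}, the vectors fixed by a subgroup of
finite index of the monodromy group form a constant sub-Hodge structure. By
(\ref{eq:macaulay}) its components with $i=1$ and $i=0$ vanish, and by complex
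conjugation so does the one with $i=-1$. Hence there are no such vectors other
than $0$. It follows that the monodromy group on $D_a$ is infinite and that the
roots of the reflections span $D_a$. By Proposition \ref{propCT} the monodromy
is Zariski dense in $\PGL(D_a)$.

By Goursat's lemma its closure in $\PGL(D_1)\times\PGL(D_2)$ is the whole
group or the graph of an isomorphism. An isomorphism takes the class of a
reflection with eigenvalue $\xi$ to that of a reflection with eigenvalue
$\xi^{\pm1}\neq\xi^2$. So the closure is the whole group. Finally, the
determinants on $D_1$ and $D_2$ have finite order.
\end{proof}

\begin{definition}\label{deffull}
An irreducible closed subvariety $Z\subset U_\CC$ has \emph{full monodromy} if
the conclusion of Lemma \ref{lemmono} holds over the smooth locus of $Z$.
\end{definition}

For such a $Z$ the orbit of the Hodge filtration under the complex algebraic
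monodromy group is all of $\cF(D)$. The Ax--Schanuel theorem for variations of
Hodge structure then has the following consequence.

\begin{proposition}\label{propBT}
\textup{(\cite{BT} thm.~1.1; cf.\ \cite{LV} \S9)}
Let $Z$ have full monodromy, let $F$ be a smooth point of $Z$, and let
$T\subset\cF(D_F)$ be a closed subvariety of codimension at least $\dim Z$.
Then the germ at $F$ of the inverse image of $T$ under the period map of $Z$
lies in a proper algebraic subvariety of $Z$.
\qed
\end{proposition}

\begin{definition}\label{definert}
A finite place $v\notin S$ of $K$ is \emph{admissible} if $K_v=\QQ_p$ for an
odd prime $p\equiv2\bmod5$.
\end{definition}

Let $v$ be admissible. \emph{We identify $\oQp$ with $\CC$ by an isomorphism
which takes $K\subset K_v$ to the given real embedding.} For $F_0\in U(\cO)$
the space $D_{F_0}\otimes K_v$ is the crystalline realization of the reduction
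of $Y_{F_0}$. It carries a linear Frobenius automorphism $\vf$, and because of
the Tate twist and the congruence on $p$ we have
\begin{equation}\label{eq:frob}
\langle\vf x,\vf y\rangle=\langle x,y\rangle\,,\qquad \vf D_a=D_{2a}.
\end{equation}
The formal horizontal sections at $F_0$ have coefficients in $K$ and converge
on the closed polydisc $\Omega$ given by $|F-F_0|_v\leq|p|_v$. For
$F\in\Omega(\QQ_p)$ parallel transport is the identification of both de Rham
spaces with the crystalline cohomology of the common reduction. So it respects
$\vf$, the pairing and the $\mu_5$-grading; see \cite{BO} and \cite{LV} \S3.
Transporting the Hodge filtration gives the rigid analytic period map
$$
\Pi:\Omega\longrightarrow\cF(D_{F_0}\otimes K_v).
$$
The next lemma and its proof are adapted from \cite{LV} \S9.

\begin{lemma}\label{lempadic}
Let $Z\subset U_K$ be a geometrically irreducible closed subvariety with full
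monodromy, and let $T\subset\cF(D_{F_0}\otimes\oQp)$ be closed of codimension
at least $126$. Then the set of $F\in Z(K)\cap\Omega$ with $\Pi(F)\in T$ is not
Zariski dense in $Z$.
\end{lemma}
\begin{proof}
Work over a finite extension of $\QQ_p$ over which $T$ is defined. The closed
analytic subspace $Z\cap\Pi^{-1}(T)$ of the affinoid $\Omega$ is given by an
ideal $I$ and has finitely many irreducible components. It suffices to treat a
component which contains a smooth $K$-point $F$ of $Z$.

Take $F$ as base point; this replaces $T$ by its parallel transport. In the
completed local ring at $F$ the ideal $I$ is generated by series
$g_1,\ldots,g_m$, namely the equations of $Z$ and the local equations of $T$
composed with the formal period map. The formal period map is defined over $K$
and is also the Taylor expansion of the complex one. So the $g_i$, viewed as
complex series, converge near $F$. By Proposition \ref{propBT} and the analytic
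Nullstellensatz there is a polynomial $h$, not identically zero on $Z$, which
lies in the ideal generated by the $g_i$ in the ring of formal power series
over $\CC=\oQp$. Enlarge the ground field so that it contains the coefficients
of $h$. By faithful flatness $h$ lies in the localization of $I$ at $F$. Hence
$h$ vanishes on every component through $F$.
\end{proof}

\section{Quadruples of subspaces over an algebraically closed field}
\label{section 2}
By (\ref{eq:frob}) all the structure on $D$ can be moved to the single space
$E=D_1$ and its dual $E^*=D_4$. We put
\begin{equation}\label{eq:dictionary}
\begin{array}{c}
b(x,y)=\langle x,\vf^2y\rangle\,,\qquad \Phi=\vf^4|_E\,,\\[.8ex]
A=\Fil^1D_1\,,\quad A'=\Fil^1D_4\,,\quad
B=\vf^{-1}\Fil^1D_2\,,\quad B'=\vf^{-1}\Fil^1D_3\,.
\end{array}
\end{equation}
Then
\begin{equation}\label{eq:asym}
b(y,x)=b(\Phi x,y)\,,\qquad b(\Phi x,\Phi y)=b(x,y).
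\end{equation}
In this section we study such data abstractly. \emph{The ground field is
algebraically closed of characteristic $0$, $E$ is a vector space of dimension
$205$, and $b$ is an arbitrary non-degenerate bilinear form on $E$.} We define
$\Phi$ by the first equation in (\ref{eq:asym}); the second one follows.

\begin{definition}\label{defquad}
A \emph{quadruple} consists of subspaces $A,B\subset E$ of dimensions $65,35$
and $A',B'\subset E^*$ of dimensions $5,15$, such that $A'$ annihilates $A$ and
$B'$ annihilates $B$. The variety of quadruples is denoted by $\cF$.

A finite increasing filtration $E_{\leq j}$, $j\in\ZZ$, is \emph{self-dual} if
$E_{\leq-j-1}$ is both the left and the right orthogonal of $E_{\leq j}$. We
then let $E^*_{\leq j}$ be the annihilator of $E_{\leq-j-1}$.
\end{definition}

A self-dual filtration is stable under $\Phi$. Together with a quadruple it
gives a \emph{graded quadruple}
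$$
Q=(\gr\,E,\ \gr\,b;\ \gr\,A,\ \gr\,A',\ \gr\,B,\ \gr\,B'),
$$
where $\gr\,b$ pairs the degrees $j$ and $-j$. An isomorphism of graded
quadruples is a graded isometry which respects the four subspaces.

Call a graded vector space $N$ \emph{symmetric} if $\dim N_j=\dim N_{-j}$ for
all $j$. We put
$$
\sigma(N)=\dim N_{>0}-\dim N_{<0}.
$$
This is additive in $N$. It vanishes on symmetric spaces, hence on their tensor
products and their symmetric and exterior squares, and on every space
$\End(N)$.

\begin{definition}\label{defbalanced}
A graded quadruple with subspaces $A,A',B,B'$ is \emph{balanced} if
$A\oplus A'$ and $B\oplus B'$ are symmetric. It is \emph{symmetric} if each of
the four spaces is symmetric.
\end{definition}

\begin{lemma}\label{lemerror}
For a balanced graded quadruple the number
$$
\delta=|\sigma(A\otimes A')|+|\sigma(B\otimes B')|
$$
is at most $612$. For a symmetric one it is $0$.
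\end{lemma}
\begin{proof}
Write $A'=A'_s\oplus N$ with $A'_s$ symmetric and as large as possible, and let
$t=\dim N$. As $A\oplus A'$ is symmetric, $A\simeq A_s\oplus N^*$ with $A_s$
symmetric. Now $\sigma$ vanishes on $A_s\otimes A'_s$ and on $N^*\otimes N$, so
$$
|\sigma(A\otimes A')|\leq t\,(\dim A_s+\dim A'_s)=t(70-2t)\leq300,
$$
because $t\leq5$. In the same way $|\sigma(B\otimes B')|$ is at most the
maximum of $t(50-2t)$ over the integers, which is $312$. The last statement is
clear.
\end{proof}

The following lemma is a variant of the usual dimension count for null cones
(cf.\ \cite{H}).

\begin{lemma}\label{lemcone}
Let a reductive group $H$ act on $X$, where $X$ is a smooth connected
projective variety or a linear representation. Let $\lambda$ be a cocharacter
of $H$, let $x_0\in X$ be fixed by $\lambda$, and put
$\Att(x_0)=\{x\,|\,\lim_{t\to0}\lambda(t)x=x_0\}$. Grade $T_{x_0}X$ by the
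weights of $\lambda$. Then
\begin{equation}\label{eq:cone}
\mathrm{codim}_X\,H\cdot\Att(x_0)\;\geq\;
\tfrac12\left(\dim X-\dim H-|\sigma(T_{x_0}X)|\right).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $H$ is connected. Let $d_+,d_0,d_-$ be the dimensions of the
parts of $T_{x_0}X$ of positive, zero and negative weight. Then
$\dim\Att(x_0)=d_+$; in the projective case this is \cite{BB}. Let $P$ be the
parabolic subgroup defined by $\lambda$ and $H_0$ the centralizer of $\lambda$.
The unipotent radical of $P$ and the stabilizer of $x_0$ in $H_0$ both preserve
$\Att(x_0)$. Therefore
$$
\dim H\cdot\Att(x_0)\leq\dim H/P+\dim H_0x_0+d_+.
$$
The orbit $H_0x_0$ consists of fixed points of $\lambda$. So its dimension is
at most $\min(\dim H_0,d_0)\leq\frac12(\dim H_0+d_0)$. Since
$\dim H/P=\frac12(\dim H-\dim H_0)$, the right hand side is at most
$\frac12(\dim H+\dim X+d_+-d_-)$.
\end{proof}

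\begin{theorem}\label{thmcodim}
Let $Q$ be a balanced graded quadruple. Assume that $\Phi$ has an eigenvalue
different from $\pm1$, or that $Q$ is symmetric. Let $T(Q)\subset\cF$ be the
set of quadruples for which some self-dual filtration has associated graded
isomorphic to $Q$. Then the Zariski closure of $T(Q)$ has codimension at least
$135$ in $\cF$.
\end{theorem}
\begin{proof}
We first replace $b$ by a structure whose automorphism group is reductive. Let
$E^\pm$ be the generalized eigenspaces of $\Phi$ for $\pm1$. From each other
pair $\{\alpha,\alpha^{-1}\}$ of eigenvalues choose one element. Let $E'$ be
the sum of the generalized eigenspaces for the chosen elements and $E''$ the
sum for their inverses. Then
\begin{equation}\label{eq:decomp}
E=E^+\oplus E^-\oplus E'\oplus E''.
\end{equation}
By (\ref{eq:asym}) the form $b(x,y)\pm b(y,x)$ is non-degenerate on $E^\pm$,
and $b$ pairs $E'$ perfectly with $E''$. Let $\beta$ be the orthogonal sum of
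these two forms and of the symmetric hyperbolic form on $E'\oplus E''$ defined
by $b|_{E'\times E''}$. The group which preserves $\beta$ and
(\ref{eq:decomp}) is
$$
C=\mathrm O(E^+)\times\mathrm{Sp}(E^-)\times\GL(E').
$$
Put $m_\pm=\dim E^\pm$ and $m=\dim E'$. Then $m_++m_-+2m=205$, with $m_-$ even
and $m_+$ odd. We identify $E$ with $E^*$ by $y\mapsto\beta(\,\cdot\,,y)$. A
quadruple now consists of four subspaces of $E$ with
$\beta(A,A')=\beta(B,B')=0$.

A filtration which is self-dual for $b$ is compatible with (\ref{eq:decomp})
and is self-dual for $\beta$. So it is split by a cocharacter of $C$. Moreover
$\gr\,\beta$ and the decomposition of $\gr\,E$ arise from $\gr\,b$ by the same
recipe, so they are respected by isomorphisms of graded quadruples.

We may assume that $T(Q)$ is not empty. Splitting one filtration, we realize
$Q$ as a grading of $E$ together with a quadruple $x_0$ of graded subspaces.
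Let $\lambda$ be the cocharacter of $C$ which acts in degree $j$ by $t^{-j}$.
For any $x\in T(Q)$, a splitting of its filtration followed by an isomorphism
with $Q$ is an element $c\in C$, and $\lim_{t\to0}\lambda(t)cx=x_0$. Hence
\begin{equation}\label{eq:TinAtt}
T(Q)\subset T:=C\cdot\Att(x_0).
\end{equation}
The set $T$ is constructible, and we estimate its dimension. Let
$W_1,W_2,W_3,W_4$ be the spaces $A,A',B,B'$ of $x_0$, and let $W$ be their
external direct sum. It has dimension $120$. The graded spaces $W$, $E^+$,
$E^-$ and $E'\oplus E''$ are symmetric.

\emph{First suppose that $m_+\leq166$ and $m_-\leq166$.} Then
$$
\dim C=\tfrac12m_+(m_+-1)+\tfrac12m_-(m_-+1)+m^2
\leq\tfrac{167}{2}(m_++m_-+2m)<17118.
$$
As a virtual graded space, $T_{x_0}\cF$ is
$$
W^*\otimes E-\sum_{i=1}^4\End(W_i)-(W_1\otimes W_2)^*-(W_3\otimes W_4)^*.
$$
So $|\sigma(T_{x_0}\cF)|\leq\delta\leq612$. By Lemma \ref{lemcone} the
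codimension of $T$ is at least $\frac12(18050-17118-612)=160$.

\emph{Now suppose that $m_\ep\geq167$ for a sign $\ep=\pm1$.} Put
$E^\sharp=E^\ep$. Let $E^\flat$ be the sum of the other three summands in
(\ref{eq:decomp}), and let $C^\flat$ be the corresponding factor of $C$. Then
$k=\dim E^\flat\leq38$. Let $\tF$ be the variety of linear maps
$u=(u^\sharp,u^\flat):W\rightarrow E$ which are injective on each $W_i$ and
satisfy
\begin{equation}\label{eq:blocks}
\beta(uW_1,uW_2)=\beta(uW_3,uW_4)=0.
\end{equation}
This is a principal bundle over $\cF$ for the group $G=\prod\GL(W_i)$, which
has dimension $5700$. So $\dim\tF=23750$, and it suffices to bound the
codimension of the inverse image $\widetilde T$ of $T$.

We begin by discarding the locus where $\dim\ker u^\sharp\geq3$. To specify a
point of $\tF$, choose successively the images of the basis vectors of
$W_2,W_4,W_3,W_1$. The first $20$ range over $E$, the next $35$ over a subspace
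of dimension $190$, and the last $65$ over a subspace of dimension $200$. If
$u^\sharp$ has rank at most $117$, then at least three of these vectors lie in
the span of $E^\flat$ and their predecessors. This span has dimension at most
$38+54=92$ for each of the first $55$ vectors, and at most $38+117=155$ for
each of the last $65$. So each of the three vectors loses at least $45$
parameters. Thus
\begin{equation}\label{eq:kernel}
\mathrm{codim}_{\tF}\,\{u\,|\,\dim\ker u^\sharp\geq3\}\geq135.
\end{equation}

On the complement we use the Gram matrix of $u^\sharp$. The space of
$\ep$-symmetric forms on $W$ has dimension $7200+60\ep$. Let $X_0$ be its
quotient obtained by forgetting the blocks $W_1\times W_2$ and $W_3\times W_4$
and their transposes. This removes $325+525=850$ coordinates. Define
$$
\pi:\tF\longrightarrow X=X_0\oplus\Hom(W,E^\flat)\,,\qquad
\pi(u)=\left(\beta(u^\sharp\,\cdot\,,u^\sharp\,\cdot\,),\;u^\flat\right).
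$$
The map $\pi$ is equivariant for $G\times C$, which acts on $X$ through
$H=G\times C^\flat$.

By (\ref{eq:blocks}) the forgotten blocks are determined by $u^\flat$. So on a
fibre of $\pi$ both $u^\flat$ and the whole Gram matrix of $u^\sharp$ are
constant. Let $N=\ker u^\sharp$. As $w$ ranges over $\Hom(W,E^\sharp)$, the
form $\beta(w\,\cdot\,,u^\sharp\,\cdot\,)$ ranges over all bilinear forms which
vanish on $W\times N$. So the image of the differential of the Gram map at
$u^\sharp$ consists of all $\ep$-symmetric forms which vanish on $N\times N$.
If $\dim N\leq2$, this image has codimension at most $3$. At such a point the
fibre of $\pi$ therefore has dimension at most
\begin{equation}\label{eq:fibre}
120\,m_\ep-(7200+60\ep)+3=\dim\tF-\dim X+3.
\end{equation}

The gradings of $W$ and $E$ extend $\lambda$ to a cocharacter of $G\times C$
which fixes the tautological point $u_0\in\tF$. Every $x\in\Att(x_0)$ lifts to
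a point $u\in\tF$ with $\lim_{t\to0}\lambda(t)u=u_0$: lift homogeneous bases of
the four graded subspaces. It follows that
\begin{equation}\label{eq:image}
\pi(\widetilde T)\subset H\cdot\Att(\pi(u_0)).
\end{equation}
Since $W$ and $E^\flat$ are symmetric, only the forgotten blocks contribute to
$\sigma(X)$. So $|\sigma(X)|\leq\delta$. Furthermore
$$
\dim X-\dim H=650+60\ep+120k-\dim C^\flat.
$$
If $\ep=1$, then $k$ is even and $C^\flat$ embeds in $\mathrm{Sp}(k)$; put
$l=k$. If $\ep=-1$, then $k$ is odd and $C^\flat$ embeds in $\mathrm O(k)$; put
$l=k-1$. In both cases $2m\leq l\leq38$ and
\begin{equation}\label{eq:moduli}
\dim X-\dim H\geq710+120\,l-\tfrac12l(l+1).
\end{equation}
The right hand side increases with $l$ in this range. If $\Phi$ has an
eigenvalue different from $\pm1$, then $l\geq2$, and by Lemma \ref{lemcone} the
right hand side of (\ref{eq:image}) has codimension at least
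$\frac12(947-612)>167$ in $X$. If $Q$ is symmetric, then $\delta=0$ and this
codimension is at least $355$. By (\ref{eq:fibre}) the part of $\widetilde T$
with $\dim\ker u^\sharp\leq2$ has codimension at least $164$ in $\tF$. Together
with (\ref{eq:kernel}) this proves the theorem.
\end{proof}

\section{Quintic threefolds over a number field}\label{section 3}
It remains to show that integral points lead to finitely many graded
quadruples, and that at a suitable place these satisfy the hypotheses of
Theorem \ref{thmcodim}. We need two standard results on Galois representations.

\begin{proposition}\label{propFaltings}
\textup{(\cite{F1}; \cite{LV} lemma 2.3)}
Fix integers $d$ and $w$ and a prime $\ell$ all of whose places lie in $S$. Up
to isomorphism there are only finitely many semisimple representations
$G_K\rightarrow\GL_d(\QQ_\ell)$ which, at every place outside $S$, are
unramified and pure of weight $w$ with Frobenius polynomial in $\ZZ[t]$.
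\qed
\end{proposition}

\begin{proposition}\label{propHecke}
\textup{(\cite{S} ch.~II, III)}
Let $L'$ be a number field and let $\psi:G_{L'}\rightarrow\oQp^\times$ be a
continuous character which is Hodge--Tate at all places above $p$. Then $\psi$
comes from an algebraic Hecke character. In particular, if under an
identification $\oQp=\CC$ almost all its Frobenius values have absolute value
$1$, then its Hodge--Tate weights at complex conjugate embeddings of $L'$ are
opposite.
\qed
\end{proposition}

Let $v$ be an admissible place, with residue characteristic $p$. For
$F\in U(\cO)$ put
$$
V=V_F=H^4_{\mathrm{prim}}(Y_{F,\oK},\oQp)(2).
$$
This is an orthogonal representation of $\Gamma=\mu_5(\oK)\rtimes G_K$. By
\cite{D2} it is pure of weight $0$, and its Frobenius polynomials have rational
coefficients which do not depend on $p$. By \cite{F2} it is de Rham at all
places above $p$ and crystalline at $v$. The group $G_K$ permutes the four
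eigenspaces $V_\chi$ of $\mu_5(\oK)$ transitively, with stabilizer $G_L$.

Choose a maximal chain
$0\subset V_{\leq-s}\subset\ldots\subset V_{\leq-1}$ of totally isotropic
$\Gamma$-stable subspaces, and put $V_{\leq j}=(V_{\leq-j-1})^\perp$ for
$j\geq0$. For $j\neq0$ the representation $\gr_jV$ is irreducible or zero.
Every subrepresentation of $\gr_0V$ is non-degenerate, since its radical is
totally isotropic. So $\gr\,V$ is a semisimple representation of $\Gamma$, and
hence of its subgroups $G_K$ and $G_L$ of finite index.

Let $V'$ be a direct sum of subquotients of the $\Gamma$-module $V$, and put
$D(V')=(V'\otimes_{\QQ_p}\Bc)^{G_{K_v}}$. Let $w$ be the place of $L$ above
$v$. The group $\mu_5(L)$ acts on
\begin{equation}\label{eq:overLw}
D(V')\otimes_{\QQ_p}L_w=(V'\otimes_{\QQ_p}\Bc)^{G_{L_w}}.
\end{equation}
The subspace on which $\zeta$ acts as $1\otimes\zeta^a$ descends to a subspace
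$D(V')_a$ of $D(V')$. The functor $D$ is exact, also for the Hodge filtrations,
and is compatible with pairings. The comparison theorem \cite{F2} identifies
$D(V)$ with $D_F\otimes_K\oQp$, with all its structures. So the filtration of
$V$ induces a self-dual filtration on the space $E$ of (\ref{eq:dictionary}).
The resulting graded quadruple $Q_F$ is obtained by applying
(\ref{eq:dictionary}) to $D(\gr\,V)$.

\begin{lemma}\label{lembalanced}
The graded quadruple $Q_F$ is balanced. If an open subgroup of $G_K$ acts on
$\gr\,V$ through an abelian quotient, then $Q_F$ is symmetric.
\end{lemma}
\begin{proof}
Fix $j$ and put $V'=\gr_jV$. Choose $\tau:L\rightarrow\oQp=\CC$ extending the
embedding of $K$. As $K$ is real, the complex conjugate $\overline\tau$ also
extends that embedding, so both $\tau$ and $\overline\tau$ belong to the place
$w$. Let $\chi$ be the character $\zeta\mapsto\tau(\zeta)^a$. By
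(\ref{eq:overLw}) the Hodge--Tate weights of the $G_L$-module $V'_\chi$ at
$\tau$ are the jumps of the filtration on $D(V')_a$, and those at
$\overline\tau$ are the jumps on $D(V')_{-a}$.

Take $a=1$, and put $n_j=\dim\gr_jA$ and $n'_j=\dim\gr_jA'$. Since $\gr_jV$ is
dual to $\gr_{-j}V$, the weights $1$ and $-1$ have multiplicities
$$
(n_j,\;n'_{-j})\quad\textrm{at }\tau\,,\qquad
(n'_j,\;n_{-j})\quad\textrm{at }\overline\tau.
$$
Proposition \ref{propHecke}, applied to $\det V'_\chi$, gives
$n_j+n'_j=n_{-j}+n'_{-j}$.

Under the additional hypothesis $V'_\chi$ becomes a sum of characters over a
finite extension $L'$ of $L$. Extend $\tau$ to $L'$ and apply Proposition
\ref{propHecke} to each character. We see that the weights at $\overline\tau$
are the negatives of those at $\tau$, so $n_j=n_{-j}$ and $n'_j=n'_{-j}$. The
same arguments with $a=2$ apply to $B$ and $B'$.
\end{proof}

\begin{lemma}\label{lemabelian}
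Suppose that at every admissible place not above $p$ all Frobenius eigenvalues
of $V$ are eighth roots of unity. Then an open subgroup of $G_K$ acts on
$\gr\,V$ through an abelian quotient.
\end{lemma}
\begin{proof}
Let $M$ be the Zariski closure of the image of $G_K$ in $\GL(\gr\,V)$. It is a
reductive group. The elements of $G_K$ which send $\zeta_5$ to $\zeta_5^2$ form
a coset of $G_L$, so the closure $M'$ of their image is a non-empty union of
components of $M$. Places of degree one have density one. So by Chebotarev's
theorem the Frobenius elements at admissible places are dense in $M'$, and
$g^8$ is unipotent for every $g\in M'$.

The semisimple part $g_s$ of such a $g$ lies in $M'$ and satisfies $g_s^8=1$.
Suppose that the identity component $M^\circ$ is not a torus. A semisimple
automorphism of a non-zero semisimple Lie algebra fixes a regular element
\cite{BM}. So $g_s$ centralizes a non-trivial torus in $M^\circ$. For an
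element $t$ of infinite order in this torus we have $g_st\in M'$, while
$(g_st)^8=t^8$ is not unipotent. This is a contradiction. So $M^\circ$ is a
torus.
\end{proof}

\begin{theorem}\label{thmmain}
Let $K\subset\RR$ be a number field which does not contain $\sqrt5$, and let
$\cO$ be a ring of $S$-integers of $K$ in which $5$ is invertible. Then
$U(\cO)$ is not Zariski dense in $U_K$. More generally, $U(\cO)\cap Z$ is not
Zariski dense in $Z$ for any geometrically irreducible closed subvariety
$Z\subset U_K$ with full monodromy.
\end{theorem}
\begin{proof}
By Lemma \ref{lemmono} it suffices to prove the second statement. Suppose that
$U(\cO)\cap Z$ is dense in $Z$. Apply Proposition \ref{propFaltings} with
$\ell=5$ to the untwisted primitive cohomology of the $Y_F$. We find a subset
$\Sigma\subset U(\cO)\cap Z$, still dense in $Z$, such that at every place
outside $S$ the Frobenius polynomial is the same for all $F\in\Sigma$.

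Admissible places exist by Chebotarev's theorem. If at one of them the common
polynomial has, after the Tate twist, a root which is not an eighth root of
unity, let $v$ be that place. Otherwise let $v$ be any admissible place. As
there are finitely many residue classes, we may assume that $\Sigma$ lies in
the polydisc $\Omega$ around one of its points $F_0$. Define $E$, $b$ and
$\Phi$ from $D_{F_0}\otimes\oQp$ as in (\ref{eq:dictionary}). This identifies
$\cF(D_{F_0}\otimes\oQp)$ with the variety of quadruples $\cF$. Parallel
transport respects $\vf$, the pairing and the $\mu_5$-grading, so
\begin{equation}\label{eq:inT}
\Pi(F)\in T(Q_F)\qquad\textrm{for all}\quad F\in\Sigma.
\end{equation}

The $Q_F$ fall into finitely many isomorphism classes. Indeed, the
semisimplification of the $G_L$-module $V_F$ does not depend on $F\in\Sigma$.
The $\Gamma$-module $\gr_jV_F$ is induced from its $\chi$-eigenspace, which is
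a direct summand of that semisimplification, and it vanishes for $|j|>410$. So
there are finitely many possibilities for the graded $\Gamma$-module
$\gr\,V_F$. Two non-degenerate invariant symmetric forms of degree $0$ on such
a module differ by a self-adjoint graded $\Gamma$-automorphism. This
automorphism has a square root which is a polynomial in it, and the square root
is an isometry between the two forms. Applying the functor $D$ gives the claim.

Each $Q_F$ satisfies the hypotheses of Theorem \ref{thmcodim}. It is balanced
by Lemma \ref{lembalanced}. With the first choice of $v$, the operator $\vf$
has an eigenvalue $\alpha$ with $\alpha^8\neq1$, because the crystalline and
$\ell$-adic Frobenius polynomials agree \cite{KM}. The restrictions of $\vf^4$
to the four spaces $D_a$ are conjugate, so $\alpha^4\neq\pm1$ is an eigenvalue
of $\Phi$. With the second choice of $v$, the quadruple $Q_F$ is symmetric by
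Lemmas \ref{lemabelian} and \ref{lembalanced}.

By (\ref{eq:inT}) and Theorem \ref{thmcodim} the set $\Pi(\Sigma)$ lies in a
closed subvariety of $\cF$ of codimension at least $135$. This contradicts
Lemma \ref{lempadic}.
\end{proof}

A smooth quintic in $\PP^4_K$ is said to have \emph{good reduction} at a finite
place $v$ if, after a linear change of coordinates over $K_v$, it is defined by
a form with $v$-integral coefficients whose reduction is smooth.

\begin{corollary}\label{cormoduli}
Let $K$ be a number field which has a real place and does not contain $\sqrt5$,
and let $S$ be any finite set of places. Then the smooth quintic threefolds
over $K$ with good reduction outside $S$ lie in a proper Zariski closed subset
of the $101$-dimensional moduli space $U_K/\GL_5$.
\end{corollary}
\begin{proof}
Enlarge $S$ so that $\cO$ is a principal ideal domain in which $5$ is
invertible. For a quintic with good reduction outside $S$, the good coordinate
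systems define lattices in $K_v^5$, almost all of which can be taken standard.
They come from one $\cO$-lattice, which is free. In a basis of this lattice a
primitive equation of the quintic lies in $U(\cO)$. By Theorem \ref{thmmain}
the Zariski closure of $U(\cO)$ is a proper subset of $U_K$. It is stable under
$\GL_5(\cO)$, which is Zariski dense in $\GL_5$. So its image in the geometric
quotient $U_K/\GL_5$ is a proper closed subset.
\end{proof}

Call $F\in U(\CC)$ \emph{Hodge generic} if the Mumford--Tate group of
$H^4_{\mathrm{prim}}(Y_F,\QQ)$ is the generic one of the family.

\begin{corollary}\label{corgeneric}
Under the hypotheses of Theorem \ref{thmmain}, the Hodge generic forms in
$U(\cO)$ define only finitely many quintics up to projective equivalence over
$\oK$.
\end{corollary}
\begin{proof}
Let $Z$ be an irreducible component of the closure of $U(\cO)$ which contains a
Hodge generic point. Its $K$-points are dense, so it is geometrically
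irreducible. By \cite{A1} the connected algebraic monodromy group of a
desingularization of $Z$ is a normal $\QQ$-subgroup of the generic
Mumford--Tate group. So it is normal in the connected algebraic monodromy group
of $U$. The latter is almost simple over $\QQ$, because the Galois group of
$\QQ(\zeta_5)$ interchanges the two factors in Lemma \ref{lemmono}. By Theorem
\ref{thmmain} the monodromy of $Z$ is not full. So it is finite, and the Hodge
filtration is locally constant on $Z$. By (\ref{eq:macaulay}) the tangent
vectors to the smooth locus of $Z$ map to zero in $R_5$, that is, they are
tangent to the orbits of $\GL_5$. Hence $Z$ lies in one orbit.
\end{proof}

\begin{remark}\label{remlimits}
The two conditions on $K$ have separate roles. The condition $\sqrt5\notin K$
provides a place of degree one at which Frobenius links all four eigenspaces.
The real place is used in Lemma \ref{lembalanced}, where it puts the two
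embeddings related by purity above the same place $v$. We have not removed
either condition.

For the finiteness conjecture of \cite{JL1} one would also have to treat the
subvarieties of the moduli space on which the monodromy is not full. Their
period images lie in smaller flag varieties, and Theorem \ref{thmcodim} gives
no bound for the codimension of $T(Q)$ inside those.
\end{remark}

\end{document}
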